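# Moderate deviations for random lattices and dense packings of convex bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every centrally symmetric convex body in $\mathbb R^d$ has a lattice packing of density at least $c\,d^2/(2^d\log d)$. Earlier bounds valid for all such bodies have order $d\,2^{-d}$ for lattice packings and $d\log d\;2^{-d}$ for packings by translates. The packing is the image of a random lattice under a single linear map, built from a centered linear statistic of that lattice. The proof combines moderate deviation bounds for the point measure of the lattice with a position of the body in which its normals are isotropic.

**Résumé.** Nous montrons que tout corps convexe symétrique de $\mathbb R^d$ admet un empilement en réseau de densité au moins $c\,d^2/(2^d\log d)$. Cet empilement s'obtient en déformant linéairement un réseau aléatoire. La preuve repose sur des bornes de déviations modérées et sur une position du corps dans laquelle ses normales sont isotropes.

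## 1. Introduction

The fluctuations of random packings are well understood in a fixed dimension. Baryshnikov, Eichelsbacher, Schreiber and Yukich [3] proved moderate deviation principles for the point measures of random sequential packing, and Gaussian limits hold at saturation for arbitrary convex solids [26]. These theorems leave aside a more basic question: how dense can a random packing of a given solid be made? In high dimensions this is a central question about packing in general, since the best bounds for an arbitrary convex body come from random constructions. For lattice packings of such a body, the order of the bound has not moved since Schmidt's work [24, 25].

We improve that bound by a factor $d/\log d$. As in [3], the main probabilistic tool is a Gaussian tail estimate for a centered point measure, on a scale between the central limit theorem and the law of large numbers. Here the points form a random lattice. Instead of rejecting the points which cause overlaps, we move them all out of the way by one linear map. The tail estimate shows that this creates no new overlap.

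A *convex body* is a compact convex set with non-empty interior. It is *symmetric* if it equals its reflection in the origin. For a convex body $S$, let $\delta_L(S)$ be the supremum of $\operatorname{vol}(S)/\det\Lambda$ over all lattices $\Lambda$ for which the sets $x+S$, $x\in\Lambda$, have disjoint interiors. This condition holds whenever $\Lambda\cap(S-S)=\{0\}$.

We write $x\cdot y$ and $|x|$ for the Euclidean product and norm, $\|\cdot\|$ and $\|\cdot\|_{HS}$ for the operator and Hilbert–Schmidt norms, and $\langle f,\mu\rangle$ for $\int f\,d\mu$. Put $t_+:=\max(t,0)$ and $H:=\{x\in\mathbb R^d:x_1>0\}$. The letters $c,C$ denote positive absolute constants which may change from line to line. All asymptotics are for $d\to\infty$ and are uniform in the body.

## 2. Random lattice packing

### 2.1. The density bound

**Theorem 2.1 (Packing of arbitrary convex bodies).** *There is an absolute constant $c>0$ such that, for all $d\ge2$ and every convex body $S\subset\mathbb R^d$,*
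$$\delta_L(S)\ \ge\ c\,\frac{d^2}{\log d}\cdot\frac{\operatorname{vol}(S)}{\operatorname{vol}(S-S)}.$$
*In particular, every symmetric convex body satisfies*
$$\delta_L(S)\ \ge\ \frac{c\,d^2}{2^d\log d}.\tag{2.1}$$

**Remarks.** (i) For symmetric bodies the Minkowski–Hlawka theorem [10] gives order $2^{-d}$, and Schmidt [24, 25] gives order $d\,2^{-d}$. For packings by translates which need not form a lattice, Schildkraut [23] obtained order $d\log d\;2^{-d}$, extending the result of Campos, Jenssen, Michelen and Sahasrabudhe [6] for balls. To our knowledge these are the best earlier bounds valid in every norm, and (2.1) improves both.

(ii) Klartag [13] proved $\delta_L\ge c\,d^2\,2^{-d}$ for the Euclidean ball by letting an ellipsoid evolve stochastically; see also [1]. His argument uses the fact that, for an ellipsoid, avoiding a lattice point is a linear condition on a quadratic form. For the ball, (2.1) is weaker than his bound by a factor $\log d$, and we have not been able to remove this factor. Some special bodies, such as $\ell_p$ balls with $p>2$, have exponentially denser packings [8].

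(iii) The Rogers–Shephard inequality $\operatorname{vol}(S-S)\le\binom{2d}{d}\operatorname{vol}(S)$ [22] now gives $\delta_L(S)\ge c\,d^{5/2}4^{-d}/\log d$ for every convex body.

### 2.2. The construction

Put $K:=S-S$, and take a random lattice having on average $V$ non-zero points in $K$. For each lattice point $x$ in or close to $K$, form a matrix of rank one which pushes $x$ out of $K$ by the shortest route. Add these matrices and subtract the mean of the sum.

Each point then receives its own push, together with a centered disturbance from all the others. In suitable coordinates, the disturbance has variance of order $V/d^2$ when the typical push has length one. We need it to be small at polynomially many points, which calls for a tail bound at about $\sqrt{\log d}$ standard deviations. This allows $V$ of order $d^2/\log d$.

**Remark.** The idea that the $d^2$ entries of a linear map can pay for about $d^2$ lattice constraints comes from [13]. Superposing rank one corrections is the Hebb rule of associative memory [11], whose capacity shows the same logarithmic loss [16]. The coordinates chosen in Section 6 are a variant of Petty's minimal surface area position [19].

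## 3. Point measures of random lattices

Let $\Lambda$ be a random lattice in $\mathbb R^d$ of determinant $1/\lambda$, with the $SL_d(\mathbb R)$-invariant law. The mean value formula of Siegel and Rogers [15, 20, 27] says that, for $1\le j<d$ and Borel $f\ge0$,
$$\mathbb E\sum_{\substack{x_1,\dots,x_j\in\Lambda\\ \text{linearly independent}}}f(x_1,\dots,x_j)=\lambda^j\int f.\tag{3.1}$$
In particular, a fixed null set almost surely contains no non-zero point of $\Lambda$.

Given a symmetric convex body $W$, put $\eta:=\Lambda\cap W\cap H$, and let $\mathcal P$ be a Poisson process of intensity $\lambda$ on $W\cap H$. The centered point measure of $\eta$ is
$$\bar\mu:=\sum_{x\in\eta}\delta_x-\lambda\operatorname{vol}|_{W\cap H}.$$
We use the same symbol for $\mathcal P$ when the context is clear.

Say that a functional of finite point sets has *order $k$* if it can be written as
$$\Psi(\eta)=\sum_{j=0}^k\ \sum_{\substack{x_1,\dots,x_j\in\eta\\ \text{distinct}}}\psi_j(x_1,\dots,x_j),\qquad|\psi_j|\le e^{d/60}.\tag{3.2}$$
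Let $\mathcal G$ be the event that any $k$ or fewer distinct points of $\eta$ are linearly independent.

**Theorem 3.1 (Poisson comparison).** *Fix $A\ge1$. Suppose that $1+\lambda\operatorname{vol}(W)\le e^{A\sqrt d}$ and $2\le k\le A\sqrt d/\log d$. If $d\ge d_0(A)$, then every $\Psi$ of order $k$ satisfies*
$$\big|\mathbb E[\Psi(\eta);\mathcal G]-\mathbb E\Psi(\mathcal P)\big|\le e^{-d/30}.$$
*In particular $\mathbf P[\mathcal G^c]\le e^{-d/30}$.*

In our applications $\Psi$ involves at most $k$ summations over $\eta$, with summands and centering constants of size $e^{O(\sqrt d)}$. Expanding and grouping coincident points gives the form (3.2) with $|\psi_j|\le(k+1)^ke^{O(k\sqrt d)}=e^{o(d)}$. Such functionals therefore have order $k$ for large $d$.

**Theorem 3.2 (MDP for lattice point measures).** *For each $d$ let $\lambda\operatorname{vol}(W)\le e^{\sqrt d}$, let $f:W\cap H\to[-1,1]$ be Borel, and put $s^2:=\lambda\int f^2$. Suppose that $\alpha\to\infty$, $\alpha/s\to0$ and $\alpha\le d^{1/5}$. Then $(\alpha s)^{-1}\langle f,\bar\mu\rangle$ satisfies the large deviation principle on $\mathbb R$ with speed $\alpha^2$ and rate function $t^2/2$.*

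**Remark.** The Poisson behavior of random lattices in high dimensions is due to Rogers [21]; see [28] for central limit theorems. Theorem 3.1 is a form of his estimates adapted to our needs, and Theorem 3.2 is the lattice counterpart of Theorem 2.1 in [3]. The packing theorem uses a non-asymptotic version of the moderate deviation upper bound, namely (5.7) below.

## 4. Proof of the Poisson comparison and of the MDP

### 4.1. Proof of Theorem 3.1

Put $U:=1+\lambda\operatorname{vol}(W)$. The hypotheses give $U^k=e^{o(d)}$ and $k^2\log k=o(d)$. Let $N_j$ be the number of linearly independent ordered $j$-tuples in $\Lambda\cap W$, with $N_0:=1$.

Restricting the sums in (3.2) to linearly independent tuples changes nothing on $\mathcal G$. By (3.1), the restricted functional has mean $\mathbb E\Psi(\mathcal P)$. It is therefore enough to show that
$$\sum_{j=0}^k\mathbb E[N_j;\mathcal G^c]\le e^{-d/20}.\tag{4.1}$$

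Let $|\cdot|_W$ be the norm with unit ball $W$, and let $\ell$ be the least norm of a non-zero lattice vector. Comparing volumes shows that, for every $r$-dimensional subspace $E$,
$$\#(\Lambda\cap E\cap tW)\le(1+2t/\ell)^r.\tag{4.2}$$

*The case $\ell\le1/2$.* Let $z$ be a shortest vector. By (3.1), the independent $j$-tuples whose span does not contain $z$ contribute at most $U^{j+1}2^{-d}$ to $\mathbb E[N_j;\ell\le1/2]$.

If the span contains $z$, then one entry can be replaced by $z$ without changing the span. By (4.2) there are at most $(3/|z|_W)^j$ possibilities for that entry. These tuples contribute at most
$$jU^{j-1}\lambda\int_{W/2}(3/|z|_W)^j\,dz\le2j\,6^jU^j2^{-d}.$$
Thus $\mathbb E[N_j;\ell\le1/2]\le2^{-d}e^{o(d)}$ for $j\le k$.

*The case $\ell>1/2$.* Let $N:=\#(\Lambda\cap W\setminus\{0\})$. Count the $2k$-tuples of these points by first choosing entries which form a basis of their span. Then (3.1) and (4.2) give
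$$\mathbb E[N^{2k};\ell>1/2]\le2^{2k}U^{2k}5^{4k^2}=e^{o(d)}.\tag{4.3}$$

Suppose that $\mathcal G$ fails, and take a minimal dependent set $x_0,\dots,x_r\in\eta$, with $r<k$. We have $r\ge2$, since two distinct proportional points of $\eta$ would force $\ell\le1/2$.

Put $M:=(4k)^k$. By (4.2), the $(M+1)^{r+1}$ sums $\sum c_ix_i$ with integers $0\le c_i\le M$ take at most $(1+4kM)^r<(M+1)^{r+1}$ values. Hence there is a non-trivial integer relation $\sum c_ix_i=0$ with $|c_i|\le M$. By minimality no $c_i$ vanishes. Relabel so that $|c_0|$ is smallest. Then $x_1,\dots,x_r$ are independent, and
$$\sum_{i=1}^ra_ix_i\in W,\qquad a_i:=-c_i/c_0,\quad|a_i|\ge1.\tag{4.4}$$

The sharp Young inequality [4] states that
$$\iint f_1(x)f_2(y)f_3(x+y)\,dx\,dy\le(\sqrt3/2)^d\prod_{i=1}^3\|f_i\|_{3/2}.$$
Applied to the indicators of $a_1W$, $a_2W$ and a translate of $W$, it gives, for every $w\in\mathbb R^d$,
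$$\operatorname{vol}\{(x,y)\in W^2:a_1x+a_2y+w\in W\}\le(\sqrt3/2)^d\,|a_1a_2|^{-d/3}\operatorname{vol}(W)^2.$$
So for fixed coefficients, the expected number of independent tuples in $\Lambda\cap W$ satisfying (4.4) is at most $U^r(\sqrt3/2)^d$. Summing over the coefficients,
$$\mathbf P[\mathcal G^c,\ \ell>1/2]\le k(2M+1)^kU^k(\sqrt3/2)^d=(\sqrt3/2)^de^{o(d)}.$$

Since $N_j\le\max(1,N^k)$, the Cauchy–Schwarz inequality and (4.3) bound the contribution of this case by $(\sqrt3/2)^{d/2}e^{o(d)}$. As $\frac12\log(2/\sqrt3)>0.07$, this proves (4.1). □

### 4.2. Proof of Theorem 3.2

Put $Y:=(\alpha/s)\langle f,\bar\mu\rangle$, and let $Y'$ be the same variable for $\mathcal P$. For fixed $\theta$, the exponential formula for Poisson integrals gives $\log\mathbb Ee^{\theta Y'}=(\theta^2/2+o(1))\alpha^2$. Hence, for fixed $r>0$ and large $d$,
$$\mathbb E(Y')^{2j}\le(2j)!\,r^{-2j}e^{r^2\alpha^2}\qquad\text{for all }j.\tag{4.5}$$
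Take $k:=2\lfloor\sqrt d/\log d\rfloor$. By Theorem 3.1, the moments of $Y$ on $\mathcal G$ up to order $k$ are within $e^{-d/30}$ of those of $Y'$.

Let $\mathcal A:=\mathcal G\cap\{|Y|\le d^{9/20}\}$. Using (4.5) with $r=1$ and $j=\lceil\alpha^2\rceil$, we see that $\mathcal A^c$ and $\{|Y'|>d^{9/20}\}$ have probability at most $e^{-c\alpha^2\log d}$.

Fix $\theta\ne0$, and let $p$ be the Taylor polynomial of $e^{\theta y}$ of degree $k/2$. Since $d^{9/20}=o(k)$, we have $p(y)=e^{\theta y}+o(1)$ uniformly on $|y|\le d^{9/20}$. By (4.5) with $r=4|\theta|$, both $\mathbb E[p(Y)^2;\mathcal G]$ and $\mathbb Ep(Y')^2$ are $e^{O(\alpha^2)}$. The Cauchy–Schwarz inequality therefore gives
$$\mathbb E[e^{\theta Y};\mathcal A]=\mathbb E[p(Y);\mathcal G]+o(1)=\mathbb Ep(Y')+o(1)=\mathbb Ee^{\theta Y'}+o(1).$$
The Gärtner–Ellis theorem [7] yields the assertion for $Y/\alpha^2$ conditioned on $\mathcal A$. The event $\mathcal A^c$ is negligible at speed $\alpha^2$. □

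## 5. Proof of the packing bound

### 5.1. Geometric input

Let $K$ be a symmetric convex body with support function $s_K$. Its signed distance function is
$$h(x)=h_K(x):=\max_{|u|=1}\big(x\cdot u-s_K(u)\big).$$
This function is even, convex and $1$-Lipschitz, and $K=\{h\le0\}$. For almost every $x$ the maximizer is unique. It is then the unit vector $n(x):=\nabla h(x)$, and
$$h(x+z)\ge h(x)+n(x)\cdot z\qquad(z\in\mathbb R^d).\tag{5.1}$$
Put $\varphi:=(1-h)_+$, the distance a point must travel to reach the level $h=1$. Let $X$ be a random vector with the even log-concave density proportional to $e^{-h_+}$. A random vector is *isotropic* if it is centered and has identity covariance.

**Proposition 5.1.** *For large $d$, every symmetric convex body in $\mathbb R^d$ has an invertible linear image $K$, together with a linear map $J:\mathbb R^d\to\mathbb R^m$, $d/2\le m\le d$, such that:*

(a) $\int e^{-h_+}\le6\operatorname{vol}(K)$, *and* $\operatorname{vol}\{h\le-t\}\le e^{-t/2}\operatorname{vol}(K)$ *for* $t\ge0$.

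(b) $\mathbb E\big[(1+\varphi(X)^2)(n(X)\cdot e)^2\big]\le C/d$ *for every unit vector $e$.*

(c) $JX$ *is isotropic and* $\|J\|\le C/\sqrt d$.

(d) *The seminorm $\sigma$ on $\mathbb R^m$ defined by*
$$\sigma(\theta)^2:=\sup_{|e|=1}\mathbb E\big[\varphi(X)^2(n(X)\cdot e)^2(JX\cdot\theta)^2\big]$$
*satisfies* $\sigma(\theta)\le C|\theta|\,d^{-1/2}\log d$ *and* $\mathbb E\sigma(JX)^2\le C$.

By (a), all moments of $\varphi(X)$ are bounded by constants depending only on their order. The proposition is proved in Section 6.

We use the following known facts about an isotropic log-concave vector $\xi$ in $\mathbb R^m$, $m\ge2$.

* **(L1)** (Borell [5].) $\mathbf P[|\xi\cdot\theta|>t]\le2e^{-ct}$ for unit vectors $\theta$.
* **(L2)** (Paouris [17, 18].) $\mathbf P[|\xi|>t]\le e^{-ct}$ for $t\ge C\sqrt m$, and $\mathbf P[|\xi|\le c\sqrt m]\le e^{-c\sqrt m}$.
* **(L3)** (Klartag [12], with Gromov–Milman [9].) For $1$-Lipschitz $f$, we have $\mathbf P[f(\xi)-\mathbb Ef(\xi)>t]\le3\exp(-ct/\sqrt{\log m})$.

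### 5.2. Proof of Theorem 2.1

In any fixed dimension, John's theorem gives a positive lower bound for $\delta_L$, so we may take $d$ large. The statement is invariant under linear maps, so we may assume that $K=S-S$ is as in Proposition 5.1. Put
$$V:=\varepsilon d^2/\log d,\qquad\lambda:=V/\operatorname{vol}(K).$$
Here $\varepsilon>0$ is a small absolute constant, and the constants below do not depend on it. By (a), every $f\ge0$ satisfies
$$\lambda\int f\le6V\,\mathbb E\big[f(X)e^{h_+(X)}\big].\tag{5.2}$$
We apply Theorem 3.1 with
$$W:=\{h\le\sqrt d\},\qquad k:=2\lceil10\sqrt d/\log d\rceil+1,\qquad A:=21.$$
This is allowed because $\lambda\operatorname{vol}(W)\le6Ve^{\sqrt d}$. In particular $\mathbf P[\mathcal G]=1-o(1)$.

*Step 1: typical lattice points.* There are absolute constants $c_0,C_1,C_2$ such that, with probability $1-o(1)$, every $y\in\Lambda\setminus\{0\}$ has the following properties.

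(i) If $h(y)<1$, then $h(y)\ge-6\log d$ and $|Jy|\ge c_0\sqrt d$.

(ii) $|Jy|\le C_1\max(h(y),\sqrt d)$.

(iii) If $h(y)\le d^{1/3}$, then $\sigma(Jy)\le C_2$.

To see this, we bound the expected number of exceptions by (3.1) and (5.2). For (i), properties (a) and (L2) give the bound $Vd^{-3}+CVe^{-c\sqrt d}$. For (ii), if $C_1$ is large then (L2) gives
$$6V\,\mathbb E\big[e^{|JX|/C_1};\,|JX|>C_1\sqrt d\big]\le CVe^{-\sqrt d}.$$
For (iii), property (d) bounds both the mean of $\sigma(JX)$ and the Lipschitz constant of $\sigma$. So (L3) gives the bound $CV\exp\big(d^{1/3}-c\sqrt d/(\log d)^{3/2}\big)$. All three bounds tend to zero.

*Step 2: the linear map.* Let
$$D:=\{x\in H:\ -6\log d\le h(x)<1,\ |Jx|\ge c_0\sqrt d\}.$$
Define the $d\times m$ matrices $F(x)$ and $Z$, and the $d\times d$ matrix $T$, by
$$F(x):=\mathbf 1_D(x)\,\varphi(x)\,\frac{n(x)(Jx)^{\mathsf T}}{|Jx|^2},\qquad Z:=\langle F,\bar\mu\rangle,\qquad T:=I+ZJ.$$
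We claim that, with probability $1-o(1)$,
$$\|Z\|\le\frac1{2C_1}\qquad\text{and}\qquad0<|\det T|\le5.\tag{5.3}$$

We have $\|F(x)\|\le b:=Cd^{-1/2}\log d$. By (5.2) and (b),
$$\Big\|\lambda\int FF^{\mathsf T}\Big\|\le\frac{CV}{d}\sup_{|e|=1}\mathbb E\big[\varphi(X)^2(n(X)\cdot e)^2\big]\le\frac{CV}{d^2}.$$
By (5.2), (L1) and the Cauchy–Schwarz inequality,
$$\Big\|\lambda\int F^{\mathsf T}F\Big\|\le\frac{CV}{d^2}\sup_{|\theta|=1}\mathbb E\big[\varphi(X)^2(JX\cdot\theta)^2\big]\le\frac{CV}{d^2}.$$

Consider first the Poisson process $\mathcal P$ in place of $\eta$. The matrix Bernstein inequality [29, Theorem 1.6] passes to Poisson integrals by binomial approximation, and gives
$$\mathbf P[\|Z\|>t]\le2d\exp\Big(-\frac{c\,t^2}{V/d^2+bt}\Big).$$
For $q:=2\lceil\log d\rceil$ and large $d$ it follows that
$$(\mathbb E\|Z\|^q)^{1/q}\le C\big(\sqrt{qV}/d+bq\big)\le C\sqrt\varepsilon.$$
The functional $\operatorname{tr}\big((ZZ^{\mathsf T})^{q/2}\big)$ has order $k$ and lies between $\|Z\|^q$ and $d\|Z\|^q$. For the lattice, Theorem 3.1 therefore gives
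$$\mathbf P\big[\|Z\|>1/(2C_1),\ \mathcal G\big]\le(2C_1)^q\big(d(C\sqrt\varepsilon)^q+e^{-d/30}\big).$$
This tends to zero if $\varepsilon$ is small. When $\|Z\|\le1/(2C_1)$, property (c) gives $\|ZJ\|<1$, so $T$ is invertible.

Since $F(x)J$ has rank at most one, for the Poisson process we have
$$\mathbb E\big[(\operatorname{tr}ZJ)^2+\|ZJ\|_{HS}^2\big]\le2\lambda\int_D\frac{\varphi(x)^2\|J\|^2}{|Jx|^2}\,dx\le\frac{CV}{d^2}=o(1).$$
By Theorem 3.1, for the lattice both $|\operatorname{tr}ZJ|$ and $\|ZJ\|_{HS}$ are at most $1$ with probability $1-o(1)$. The arithmetic–geometric mean inequality then gives
$$|\det T|\le\big(\operatorname{tr}(T^{\mathsf T}T)/d\big)^{d/2}\le\exp\big(\operatorname{tr}ZJ+\tfrac12\|ZJ\|_{HS}^2\big)\le5.$$
This proves (5.3).

*Step 3: moderate deviations of the disturbance.* Let $\mathcal Y$ be the set of $y\in W\cap H$ satisfying (ii) and (iii). For $y\in\mathcal Y$ and a finite set $\zeta\subset W\cap H$, put
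$$\kappa_y(x):=n(y)\cdot F(x)Jy,\qquad R(y,\zeta):=\sum_{x\in\zeta}\kappa_y(x)-\lambda\int\kappa_y,\qquad t(y):=\max(h(y),1).$$
We claim that, with probability $1-o(1)$,
$$|R(y,\eta\setminus\{y\})|<t(y)\qquad\text{for all }y\in\eta\cap\mathcal Y.\tag{5.4}$$

Fix $y\in\mathcal Y$. We may assume $Jy\ne0$, since otherwise $\kappa_y=0$. Put $\theta:=Jy/|Jy|$. As $|Jy|\le C_1\sqrt d$, the definitions of $D$ and $\sigma$, with (5.2), give
$$\lambda\int\kappa_y^2\le\frac{CV}{d^2}\,\sigma(Jy)^2,\qquad|\kappa_y(x)|\le\frac{C\log d}{\sqrt d}\,|Jx\cdot\theta|.\tag{5.5}$$

Let $|u|\le d^{2/5}$. For large $d$ we then have $|u\kappa_y(x)|\le d^{-1/11}|Jx\cdot\theta|$. Split the following integral according to whether $|Jx\cdot\theta|\le d^{1/11}$, and use (5.2) and (L1) on the remaining part:
$$\lambda\int\kappa_y^2e^{|u\kappa_y|}\le e\lambda\int\kappa_y^2+\frac1d\le v(y):=\frac{C\varepsilon\,(1+\sigma(Jy)^2)}{\log d}.$$
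Consequently
$$\mathbb Ee^{uR(y,\mathcal P)}=\exp\Big(\lambda\int(e^{u\kappa_y}-1-u\kappa_y)\Big)\le e^{v(y)u^2}.$$
For even $q\le k$ we may take $u=\sqrt{q/v(y)}$, which is at most $d^{2/5}$ for large $d$. Since $r^q\le q!\cosh r$ for real $r$, we obtain
$$\mathbb ER(y,\mathcal P)^q\le\big(e^2q\,v(y)\big)^{q/2}.\tag{5.6}$$

We now choose an even integer $q(y)\le k-1$ such that
$$\mathbb E\big(R(y,\mathcal P)/t(y)\big)^{q(y)}\le d^{-4}e^{-h_+(y)}.\tag{5.7}$$

* If $h(y)\le d^{1/3}$, take $q(y):=2\lceil t(y)+2\log d\rceil$. By (iii), $v(y)\le C\varepsilon/\log d$. Hence $e^2q(y)v(y)/t(y)^2\le C\varepsilon\le e^{-2}$ for small $\varepsilon$. By (5.6), the left side of (5.7) is at most $e^{-q(y)}\le d^{-4}e^{-2t(y)}$.

* If $d^{1/3}<h(y)\le\sqrt d$, take $q(y):=k-1$. By (d), $v(y)\le C\log d$. Hence $e^2q(y)v(y)/t(y)^2\le Cd^{-1/6}\le d^{-1/7}$. The left side of (5.7) is at most $d^{-(k-1)/14}\le e^{-10\sqrt d/7}\le d^{-4}e^{-\sqrt d}$.

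Now consider the non-negative functional
$$\Psi(\zeta):=\sum_{y\in\zeta\cap\mathcal Y}\big(R(y,\zeta\setminus\{y\})/t(y)\big)^{q(y)}.$$
It has order $k$, because $q(y)\le k-1$ and both $|\kappa_y|$ and $\lambda\int|\kappa_y|$ are at most $d^3$. The Mecke formula, (5.7) and (5.2) give $\mathbb E\Psi(\mathcal P)\le6Vd^{-4}$. By Theorem 3.1, $\mathbb E[\Psi(\eta);\mathcal G]=o(1)$. If (5.4) fails then $\Psi(\eta)\ge1$, so the claim follows.

*Step 4: conclusion.* Choose a lattice $\Lambda$ for which (i)–(iii), (5.3) and (5.4) hold. We may also assume that every non-zero point of $\Lambda$ lies in $H\cup(-H)$ and is a point of differentiability of $h$. Let $y\in\Lambda\cap H$.

If $h(y)>\sqrt d$, then (ii) and (5.3) give
$$h(Ty)\ge h(y)-\|Z\|\,|Jy|\ge h(y)/2>0.$$

If $h(y)\le\sqrt d$, then $y\in\eta\cap\mathcal Y$. By (i), either $y\in D$ or $\varphi(y)=0$, and in both cases $\kappa_y(y)=\varphi(y)$. Since $h+\varphi=t$, inequalities (5.1) and (5.4) give
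$$h(Ty)\ge h(y)+n(y)\cdot ZJy=t(y)+R(y,\eta\setminus\{y\})>0.$$

By symmetry, $T\Lambda\cap K=\{0\}$. So $T\Lambda$ is a packing lattice for $S$, and its density is
$$\frac{\lambda\operatorname{vol}(S)}{|\det T|}\ge\frac V5\cdot\frac{\operatorname{vol}(S)}{\operatorname{vol}(S-S)}.$$
This proves Theorem 2.1, given Proposition 5.1. □

## 6. Proof of Proposition 5.1

### 6.1. The choice of position: proof of (a) and (b)

For a symmetric convex body $K$, let $a(K)$ be its surface area divided by its volume, and put
$$\omega(t):=\operatorname{vol}\{h_K\le t\}/\operatorname{vol}(K).$$
Since $h_K$ is convex, $\omega$ is log-concave by the Brunn–Minkowski inequality. Also $\omega(0)=1$, and the right derivative of $\omega$ at $0$ is $a(K)$. Together with Steiner's formula this gives
$$\omega(t)\le e^{a(K)t}\quad(t\in\mathbb R),\qquad\omega(t)\ge1+a(K)t\quad(t\ge0).\tag{6.1}$$

The function $L\mapsto a(LK)$ is continuous on $SL_d(\mathbb R)$. It tends to infinity as $L$ leaves compact sets, as one sees from an inscribed ball. After dilating $K$, we may therefore assume that its minimum is $1/2$.

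Let $g(t):=e^{-t}$ for $t>0$ and $g(t):=1-t^2/2$ for $t\le0$. Define
$$\Phi(K):=\frac1{\operatorname{vol}(K)}\int g(h_K(x))\,dx=G(K)-\int_0^\infty t\,\omega(-t)\,dt,$$
where
$$G(K):=\frac1{\operatorname{vol}(K)}\int e^{-h_+}=\int_0^\infty e^{-t}\omega(t)\,dt.$$
For each body $LK$, (6.1) shows that the subtracted integral lies in $[0,4]$ and that $G\ge1+a$. For the body with $a=1/2$, it shows that $G\le2$.

For $L\in SL_d(\mathbb R)$ we have
$$h_{LK}(Lx)=\max_{|u|=1}\frac{x\cdot u-s_K(u)}{|(L^{\mathsf T})^{-1}u|}.\tag{6.2}$$
Thus $h_{LK}(Lx)$ is $h_K(x)$ times a factor between the extreme singular values of $L$. By dominated convergence, $L\mapsto\Phi(LK)$ is continuous. Since $\Phi\ge a-3$, it attains its minimum, and the minimum is at most $2$. Replace $K$ by a minimizing body. Then $G(K)\le6$ and $a(K)\ge1/2$, which gives (a).

Next take $L=e^{\tau B}$, with $B$ symmetric and of trace zero. Wherever the maximizer $n(x)$ is unique, the right side of (6.2) has derivative $h(x)\,n(x)\cdot Bn(x)$ at $\tau=0$. The singular value bound allows differentiation under the integral sign. Minimality therefore gives
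$$\int w(h)\,n\cdot Bn\,dx=0,\qquad w(t):=-tg'(t)=\begin{cases}te^{-t},&t>0,\\ t^2,&t\le0.\end{cases}$$
As $B$ is arbitrary, every unit vector $e$ satisfies
$$\int w(h)(n\cdot e)^2\,dx=\frac1d\int w(h)\,dx.\tag{6.3}$$

We check that the last integral is at most $C\operatorname{vol}(K)$. The part with $h\le0$ is at most $8\operatorname{vol}(K)$. The part with $h>0$ is at most $\operatorname{vol}(K)\int_0^\infty te^{-t}\omega(t)\,dt$. The function $e^{-t}\omega(t)$ is log-concave on $[0,\infty)$, equals $1$ at $0$, and has integral at most $6$. It is therefore at most $1/2$ at $t=12$, and at most $2^{-t/12}$ for $t\ge12$. This gives the required bound.

On $\{|h|\ge1\}$ we have $(1+\varphi^2)e^{-h_+}\le5w(h)$, so (6.3) controls this region. For the layer $\{|h|\le1\}$, consider the map $x\mapsto x+2n(x)$. It raises $h$ by $2$ and preserves $n$. It does not decrease distances, because $n$ is the gradient of a convex function, so it does not decrease volumes. Applying this to the sets $\{|h|\le1,\ (n\cdot e)^2>r\}$ and integrating over $r$, we get
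$$\int_{\{|h|\le1\}}(n\cdot e)^2\,dx\le\int_{\{1\le h\le3\}}(n\cdot e)^2\,dx\le C\int w(h)(n\cdot e)^2\,dx.$$
Since $\int e^{-h_+}\ge\operatorname{vol}(K)$, this proves (b).

### 6.2. The choice of $J$: proof of (c)

Let $\Sigma$ be the covariance matrix of $X$. For a unit vector $e$, integration by parts and (b) give
$$1=\mathbb E\big[(X\cdot e)(n(X)\cdot e);\,h(X)>0\big]\le(e\cdot\Sigma e)^{1/2}(C/d)^{1/2}.$$
Hence $\|\Sigma^{-1/2}\|\le C/\sqrt d$.

Let $\nu$ be the law of $\Sigma^{-1/2}X$, which is isotropic and log-concave. For $f$ with $\nu$-mean zero, put
$$\|f\|_{-1}:=\sup\Big\{\int fu\,d\nu:\int|\nabla u|^2d\nu\le1\Big\}.$$
We use two further known results.

* **(L4)** (Barthe–Klartag [2].) If $f$ is smooth, $f$ and $\nabla f$ lie in $L^2(\nu)$, and $\int\nabla f\,d\nu=0$, then $\operatorname{Var}_\nu f\le\sum_i\|\partial_if\|_{-1}^2$.
* **(L5)** (Klartag–Lehec [14].) $\sum_{i=1}^d\|x_i\|_{-1}^2\le Cd$.

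By (L5), the quadratic form $\theta\mapsto\|x\cdot\theta\|_{-1}^2$ has trace at most $Cd$. It is therefore at most $2C|\theta|^2$ on some subspace $E$ of dimension $m\ge d/2$. Identify $E$ with $\mathbb R^m$, and let $J$ be $\Sigma^{-1/2}$ followed by orthogonal projection onto $E$. Then (c) holds.

Put $\xi:=JX$. The partial derivatives of a quadratic form supported on $E$ are linear forms given by vectors of $E$. So (L4) yields
$$\operatorname{Var}(\xi\cdot M\xi)\le C\|M\|_{HS}^2\tag{6.17}$$
for every symmetric $m\times m$ matrix $M$.

### 6.3. Proof of (d)

Let $|\theta|=1$, and split the expectation defining $\sigma(\theta)^2$ at $|\xi\cdot\theta|=C\log d$. By (b), the first part is at most $C(\log d)^2/d$. By (L1) and Hölder's inequality, the second is at most $C/d$. This is the first assertion of (d).

For the second assertion, put
$$\rho:=\varphi(X)^2\,n(X)n(X)^{\mathsf T},\qquad M_{ij}:=\mathbb E[\rho_{ij}\,\xi\xi^{\mathsf T}]\quad(1\le i,j\le d).$$
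Then $\sigma(\theta)^2$ is the operator norm of the $d\times d$ matrix $Q(\theta):=(\theta\cdot M_{ij}\theta)_{i,j}$. Hence
$$\mathbb E\sigma(\xi)^2\le\|\mathbb EQ(\xi)\|+\Big(\sum_{i,j}\operatorname{Var}(\xi\cdot M_{ij}\xi)\Big)^{1/2}.\tag{6.18}$$

We have $\mathbb EQ(\xi)=\mathbb E[\rho\,|\xi|^2]$. Splitting at $|\xi|=C\sqrt d$, and using (b) on one part and (L2) with Hölder's inequality on the other, shows that this matrix has norm at most $C$.

For the variance term, write $M_{ij}=(\mathbb E\rho_{ij})I+M'_{ij}$. By (6.17),
$$\|M'_{ij}\|_{HS}^2=\operatorname{Cov}(\rho_{ij},\,\xi\cdot M'_{ij}\xi)\le C(\mathbb E\rho_{ij}^2)^{1/2}\|M'_{ij}\|_{HS}.$$
Now $\sum_{i,j}\rho_{ij}^2=\varphi(X)^4$, and (b) gives $\|\mathbb E\rho\|_{HS}^2\le C/d$. Therefore
$$\sum_{i,j}\|M_{ij}\|_{HS}^2\le2m\|\mathbb E\rho\|_{HS}^2+C\,\mathbb E\varphi(X)^4\le C.$$
A second use of (6.17) bounds the last term in (6.18). This completes the proof of Proposition 5.1, and hence of Theorem 2.1. □

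**Remark.** The results (L3)–(L5) affect only the power of the logarithm. Without them, take $J=\Sigma^{-1/2}$, drop (iii), and use only the first assertion of (d). The same proof then gives Theorem 2.1 with $(\log d)^3$ in place of $\log d$.
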